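# Exponentially long stability of oscillons in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the real nonlinear Klein–Gordon equation on $\mathbb R^3$ with large speed of light $c$. We prove that solutions starting near a ground state of the limiting Schrödinger equation stay near the set of ground states for times $e^{\kappa c}$. The neighbourhood of admissible data does not depend on $c$. No symmetry, spectral or non-resonance assumption is made. The result covers the $\phi^4$–$\phi^6$ model and answers a question of Pasquali for these ground states. The proof combines a modulated Fourier expansion, valid on the whole time interval, with a Noether identity.

## 1. Introduction and results

We study real solutions of
$$Lu+f(u)=0,\qquad L=c^{-2}\partial_t^2-\Delta+c^2,\qquad x\in\mathbb R^3,\quad c\gg1. \tag{1}$$
In the variables $(c^2t,cx)$ this is $\Box u+u+c^{-2}f(u)=0$, a scalar field with a nearly quadratic potential. Simulations of such equations show localized, nearly periodic solutions with very long lifetimes, called *oscillons*. A real field has no conserved charge that could stabilize them.

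### Previous results

Kasuya, Kawasaki and Takahashi [KKT] proposed that oscillons minimize an averaged energy at a fixed value of an adiabatic invariant. Formal calculations predict exponentially slow decay [SK, MTY], which in our units means lifetimes $e^{\mathrm{const}\cdot c}$. For $f=-u^3+u^5$, Amin and Shirokoff [AS] gave a formal linear stability analysis for $t=O(1)$. They also pointed out possible parametric instabilities at frequencies of order $c$.

The closest rigorous results are the following.

* Convergence of (1) to a nonlinear Schrödinger equation (NLS) on bounded time intervals is classical; see [MN]. For the cubic equation there are convergence rates [BLZ, LW], including estimates up to $t\sim c$ in the defocusing case.
* Pasquali [P2] reached certain polynomial times in $c$ for small dispersing solutions. In [P1, §2] he asked for a proof that solutions starting near the stable standing waves of the cubic–quintic NLS stay near them for long times.
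* In one dimension there are special long-lived solutions: breathers with exponentially small tails [Lu, GGSZ], and KAM solutions on a bounded domain [BBG].
* Exponentially long stability of breathers is known on lattices [Ba, PPP], where the linear frequencies are bounded.

To my knowledge, stability of oscillons for (1) was not known even on polynomial time scales.

### New results

Put
$$\Lambda=(1-\Delta/c^2)^{1/2},\qquad \Omega=c^2(\Lambda-1)=-\Delta(\Lambda+1)^{-1},\qquad \psi=u+ic^{-2}\Lambda^{-1}u_t .$$
Then (1) becomes
$$i\psi_t=c^2\Lambda\psi+\Lambda^{-1}f(\operatorname{Re}\psi). \tag{2}$$
Let $F'=f$ and $F(0)=0$. The energy of the limiting NLS is
$$E(\psi)=\tfrac14\|\nabla\psi\|_2^2+\int\bar F(|\psi|)\,dx,\qquad \bar F(\rho)=\frac1{2\pi}\int_0^{2\pi}F(\rho\cos\theta)\,d\theta .$$
Let $E_\mu=\inf\{E(\psi):\psi\in H^1,\ \|\psi\|_2^2=\mu\}$, and let $\mathcal G_\mu$ be the set of minimizers. We use two hypotheses.

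**(A)** $f$ is entire, real on $\mathbb R$, and $f(u)=O(u^3)$ at $0$.

**(B)** $|f(u)|\le C(1+|u|^5)$ and $uf(u)\ge-Cu^2$ on $\mathbb R$.

**Theorem 1 (stability of oscillons).** Assume (A), (B) and $E_\mu<0$. Then $\mathcal G_\mu\neq\emptyset$, and there is $\kappa>0$ with the following property. For every $\varepsilon>0$ there are $\delta,c_0>0$ such that, if $c\ge c_0$ and $\operatorname{dist}_{H^3}(\psi(0),\mathcal G_\mu)\le\delta$, then the solution of (2) exists for $|t|\le e^{\kappa c}$ and
$$\sup_{|t|\le e^{\kappa c}}\operatorname{dist}_{H^1}(\psi(t),\mathcal G_\mu)\le\varepsilon .$$

If $\bar F$ is negative somewhere, testing with wide plateaus shows that $E_\mu<0$ for all large $\mu$. So the theorem applies to $f=-u^3+u^5$ and to the axion-type nonlinearity $f=\sin u-u$. The time scale has the formally predicted order. We do not prove a matching upper bound on the lifetime.

Theorem 1 rests on an adiabatic theorem. The conserved energy $H=\frac12c^2\|\Lambda\psi\|_2^2+\int F(u)$ splits as $H=c^2I+E_c$, where
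$$I=\tfrac12\|\Lambda^{1/2}\psi\|_2^2+c^{-2}\!\int\big(F(u)-\bar F(|\psi|)\big),\qquad E_c=\mathcal K+\int\bar F(|\psi|),\qquad \mathcal K=\tfrac12\langle\Lambda\Omega\psi,\psi\rangle .$$
The leading term of $I$ is the action: harmonic energy divided by frequency, summed over all modes.

**Theorem 2 (adiabatic invariance).** Assume (A), and let $\mathcal G\ne\emptyset$ be bounded in $H^{70}(\mathbb R^3;\mathbb C)$. There are $\delta,\kappa,R>0$ such that the following holds for large $c$. Let $0\le T\le e^{\kappa c}$, and let $\psi\in C([0,T];H^3)$ solve (2) with
$$\operatorname{dist}_{H^3}(\psi(0),\mathcal G)\le\delta,\qquad \sup_{0\le t\le T}\operatorname{dist}_{H^1}(\psi(t),\mathcal G)\le\delta .$$
Then $|\psi|\le R$ on $[0,T]\times\mathbb R^3$. Moreover, uniformly in $\psi$ and $T$,
$$c^2|I(\psi(T))-I(\psi(0))|=|E_c(\psi(T))-E_c(\psi(0))|\longrightarrow0\qquad(c\to\infty).$$

### Method

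The starting point is the argument of Gauckler, Hairer and Lubich [GHL]. One expands the solution in harmonics of a single fast phase, with slowly varying coefficients. Invariance under shifts of that phase then gives an almost conserved action, as in Noether's theorem.

In [GHL] the expansion is restarted on short intervals, which works because the action controls the norm needed to restart. Here we would need an analytic norm, and the action gives no such control. We therefore construct one decomposition $u=a+r$ on the whole interval. The part $a$ is a modulated Fourier series with exponentially decaying coefficients. The remainder $r$ need not tend to zero as $c\to\infty$, but it is square integrable in time. This suffices, because the terms linear in $r$ cancel in the Noether identity.

The splitting into a smooth and a dispersive part is in the spirit of Tao [T]. The stroboscopic differences in Lemma 6 are related to discrete averaging [GV]. The final variational step is that of Cazenave and Lions [CL].

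## 2. Linear estimates

Implicit constants never depend on $c$ or $T$. We write $L^aL^b=L^a_t(\mathbb R;L^b_x)$ and $I_n=[n,n+1]$. The $P_\lambda$, with $\lambda\ge1$ dyadic, are inhomogeneous Littlewood–Paley projections. Fix
$$p=\tfrac{20}3,\qquad p'=\tfrac{20}{17},\qquad q=\tfrac{20}7,\qquad\text{so that}\qquad \tfrac1p+\tfrac1q=\tfrac12,\quad \tfrac1p+\tfrac2q=\tfrac1{p'} .$$
The symbol of $L$ is $\hat L=|\xi|^2-z$, where $z=\tau^2/c^2-c^2$. Put $U(t)=e^{-itc^2\Lambda}$ and
$$\Gamma g=-i\int_{-\infty}^tU(t-s)\Lambda^{-1}g(s)\,ds,\qquad Gg=\int_{-\infty}^t\Lambda^{-1}\sin\big(c^2(t-s)\Lambda\big)g(s)\,ds .$$
Thus $LGg=g$, and $\operatorname{Re}\Gamma g=-Gg$ for real $g$.

We use three known estimates.

**Dispersion** (rescaled from [NS, §2.5]):
$$\|U(t)P_{\le\lambda}\|_{L^1\to L^\infty}\lesssim\min\big(\lambda^3,\langle\lambda/c\rangle^{5/2}|t|^{-3/2}\big). \tag{3}$$

**Uniform resolvent bound** [KRS]. On $\mathbb R^3$, including boundary values on $z>0$,
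$$\|(-\Delta-z)^{-1}\|_{L^{4/3}\to L^4}\lesssim|z|^{-1/4}. \tag{4}$$

**Weighted extension bound** [CIW, Theorem 1.2]. Let $\Sigma\subset\mathbb R^4$ be a compact strictly convex $C^2$ hypersurface patch with nonzero Gaussian curvature. If $W$ is a measurable subset of a ball of radius $\mathsf R\ge1$, then
$$\int_W|\widehat{g\,d\Sigma}|^2\le C_{\Sigma,\epsilon}\mathsf R^\epsilon\sup_{\mathsf T}|W\cap\mathsf T|^{2/5}\,\|g\|_{L^2(\Sigma)}^2 . \tag{5}$$
Here $\mathsf T$ ranges over tubes of length $\mathsf R$ and radius $\mathsf R^{1/2}$ that are parallel to a normal of $\Sigma$ on $\operatorname{supp}g$.

**Lemma 3.** $\|U(t)\varphi\|_{L^2_xL^\infty_t(I_0)}\lesssim\|\varphi\|_{H^1}$.

*Proof.* We may replace $U(t)$ by $e^{-it\Omega}$. For $\lambda>c$, Sobolev's inequality in $t$ gives the bound $(c\lambda)^{1/2}\|P_\lambda\varphi\|_2$, which sums to $O(\|\varphi\|_{H^1})$. So it suffices to prove the bound $\lambda^{9/10}\|\varphi\|_2$ when $\hat\varphi$ is supported in $|\xi|\lesssim\lambda\le c$.

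If $\lambda\ge c^{1/2}$, put $\nu=c$ and $v=e^{-it\Omega}\varphi$. If $\lambda<c^{1/2}$, then $\Omega-|\xi|^2/2=O(1)$ on the support. Expanding its exponential in a power series reduces the claim to $v=e^{it\Delta/2}\varphi$, and we put $\nu=\lambda$. In the variables $(\nu^2t,\nu x)$, $v$ is an extension from a fixed patch of the hyperboloid or of the paraboloid.

Let $B_\nu$ be a spatial ball of radius $\nu$, let $t(x)\in[0,1]$ be measurable, and set
$$W=\{(t,x):x\in B_\nu,\ t(x)\le t\le t(x)+\lambda^{-2}\}.$$
Apply (5) in the rescaled variables, with $\mathsf R\sim\nu^2$. In the original variables, the spatial projection of each relevant tube lies within $O(1)$ of a segment of length $O(\lambda)$. So the tube meets $W$ in measure $O(\lambda^{-1})$. Undoing the scaling gives
$$\nu^5\int_W|v|^2\lesssim\nu^{2\epsilon}(\nu^5/\lambda)^{2/5}\nu^3\|\varphi\|_2^2 .$$
The same bound holds for $\lambda^{-2}v_t$. Since $\nu\le\lambda^2$,
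$$\int_{B_\nu}|v(t(x),x)|^2dx\lesssim\lambda^2\int_W\big(|v|^2+\lambda^{-4}|v_t|^2\big)\lesssim\lambda^{8/5+4\epsilon}\|\varphi\|_2^2 .$$
For $|t|\le1$ and $|x|\ge C\lambda$, the kernel of the frequency-localized propagator is $O(\lambda^3(\lambda|x|)^{-10})$. Since $\nu\ge\lambda$, we can localize the data to $CB_\nu$ and sum over a boundedly overlapping cover by such balls. ∎

Fix $J=[-1,T_*+1]$ with $T_*\ge0$, and define
$$\|g\|_Y^2=\sum_{n\in\mathbb Z}\big(\|g\|_{L^1_xL^2_t(I_n)}+\|g\|_{L^2(I_n\times\mathbb R^3)}\big)^2,\qquad \|g\|_{Y^2}=\sum_{|\gamma|\le2}\|\partial_x^\gamma g\|_Y,$$
$$\|h\|_Z=\sup\{|\langle h,g\rangle|:\|g\|_Y\le1,\ \operatorname{supp}g\subset J\times\mathbb R^3\},\qquad \|r\|_X=\|r\|_{L^2W^{1,p}}+\|\nabla^2r\|_Z .$$
Minkowski's inequality gives $Y\subset L^2L^{p'}$. Hence $\|r\|_X\lesssim\|r\|_{L^2W^{2,p}}$.

Let $\chi_0$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $1\ll K\le c/100$, let $S_K$ be the space-time multiplier with symbol
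$$s_K(\tau)\,\chi_0\big(|\xi|/(4K)\big),\qquad s_K(\tau)=\chi_0\big((|\tau|-c^2)/K^2\big).$$
Its kernel is real and uniformly bounded in $L^1$.

**Lemma 4.** For $g$ supported in $J\times\mathbb R^3$:

(a) $\|U(t)\varphi\|_{L^2L^p}\lesssim\|\varphi\|_{H^1}$.

(b) $\|\Gamma g\|_{L^\infty H^{7/4}}+\|\Gamma g\|_{L^2W^{1,p}}\lesssim\|g\|_{Y^2}$.

(c) $\|G(1-S_K)g\|_{L^2W^{i,p}}\lesssim K^{i-6/5}\|g\|_{Y^2}$ for $i=0,1$.

(d) $\|G(1-S_K)g\|_Z\lesssim(K^{-1/6}+c^{-1}\log|J|)\|g\|_Y$.

*Proof.* Interpolating (3) with unitarity gives
$$\int\|U(t)P_\lambda\|_{L^{p'}\to L^p}\,dt\lesssim\int\min\big(\lambda^3,\langle\lambda/c\rangle^{5/2}|t|^{-3/2}\big)^{7/10}dt\lesssim\lambda^{1/10}\langle\lambda/c\rangle^{5/3}.$$
By $TT^*$, the map $UP_\lambda:L^2\to L^2L^p$ has norm $\lesssim\lambda^{1/20}\langle\lambda/c\rangle^{5/6}$. This gives (a). By duality, $\Gamma P_\lambda:L^2L^{p'}\to L^\infty L^2$ has norm $\lesssim\lambda^{1/20}$. By Young's inequality, $\Gamma P_\lambda:L^2L^{p'}\to L^2L^p$ has norm $\lesssim\lambda^{23/30}$. These two bounds give (b), and they give (c) for frequencies $|\xi|\gtrsim K$.

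Where $s_K\ne1$ we have $|z|\ge K^2$. So for $|\xi|\le K/2$ the symbol of $G(1-S_K)$ is $O(K^{-2})$. Plancherel's theorem and $H^2\subset L^p$ complete (c).

For (d), first note that $\hat L\ge10K^2$ on the support of $s_K(\tau)\big(1-\chi_0(|\xi|/(4K))\big)$. This part of $1-S_K$ contributes $O(K^{-2})$. It remains to treat $G(1-s_K)$.

Let $g,g'$ have $Y$-norm one and time supports in $I_n,I_{n'}$, and put $N=|n-n'|$. We claim that
$$|\langle Gg,g'\rangle|\lesssim\langle N\rangle^{-3/2}+(c\langle N\rangle)^{-1}. \tag{6}$$
For $N\le4$ this follows from $L^2$ boundedness. For $N>4$, split the kernel $G(t,x)$ at $|x|=cN/4$.

* Inside the light cone the kernel is $-c^3J_1(s)/(4\pi s)$, where $J_1$ is the Bessel function and $s=(c^4t^2-c^2|x|^2)^{1/2}$. It is therefore $O(N^{-3/2})$ for $|x|\le cN/4$ and $|t|\ge N-1$.
* For fixed $x$, the time Fourier transform of $G(\cdot,x)$ is the kernel of $(-\Delta-z)^{-1}$, of modulus at most $(4\pi|x|)^{-1}$. So the part $|x|>cN/4$ maps $L^1_xL^2_t$ to $L^\infty_xL^2_t$ with norm $O((cN)^{-1})$.

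This proves (6). The time kernel of $s_K$ is $O(K^2\langle K^2t\rangle^{-10})$, so (6) also holds for $G(1-s_K)$.

On the other hand, (4), Plancherel and Minkowski show that $G(1-s_K)$ maps $L^{4/3}_xL^2_t$ to $L^4_xL^2_t$ with norm $O(K^{-1/2})$. By Schur's test, the norm in (d) is therefore at most a constant times
$$\sum_{N\le|J|+2}\Big(\min(K^{-1/2},\langle N\rangle^{-3/2})+(c\langle N\rangle)^{-1}\Big)\lesssim K^{-1/6}+c^{-1}\log|J| .\qquad∎$$

## 3. Modulated Fourier series

Let $\Box_j$, $j=(l,m)\in\mathbb Z\times\mathbb Z^3$, be the multipliers of a smooth partition of unity in $(\tau,\xi)$. We take it to consist of the translates of an even function supported in $(-1,1)^4$. Define
$$\alpha(\tau)=\operatorname{dist}(\tau,c^2\mathbb Z)^{1/2},\qquad d(\tau,\xi)=\max\big(\alpha(\tau),\ |\xi|/4,\ |\tau|^{1/2}/c\big).$$
The functions $\alpha^2$, $\alpha$ and $d$ are subadditive, and $\#\{j:d(j)\le s\}\lesssim s^7$ for $s\ge1$. For $0<\sigma\le1$ put
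$$\|h\|_{\mathcal A^s}=\sum_j(1+d(j))^{60}e^{\sigma d(j)}\|\Box_jh\|_{L^\infty L^s},\qquad \|h\|_{\mathcal B^s}=\sum_j(1+d(j))^{5}e^{\sigma d(j)/5}\|\Box_jh\|_{L^\infty L^s}.$$
A bound in these norms says that $h=\sum_kh_k(t,x)e^{ikc^2t}$, with coefficients that vary slowly in $t$ and are analytic in $x$.

By subadditivity, both families of norms satisfy Hölder's inequality up to a constant. By Bernstein's inequality, the spaces increase with $s$. These constants do not depend on $\sigma$.

Fix a nondecreasing function $\theta$ of Gevrey class $3/2$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. A *cutoff of width $\eta$* is a function $\theta((t-t_1)/\eta)\,\theta((t_2-t)/\eta)$. Its pieces $\Box_{(l,m)}$ vanish for $m\ne0$ and are $O_\eta(e^{-2|l|^{1/2}})$ for $m=0$. So its $\mathcal A^\infty$ norm is $O_\eta(1)$, uniformly in $t_1,t_2$.

If $h$ is supported in $J\times\mathbb R^3$, then
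$$\|\Box_jh(t)\|_{L^s}\lesssim e^{-\sigma d(j)/10}\langle\operatorname{dist}(t,J)\rangle^{-2}\|h\|_{\mathcal B^s}. \tag{7}$$
This is the geometric mean of the bound given by the norm and the bound given by the decay of the kernel of $\Box_j$.

**Lemma 5.** Let $\|a\|_{\mathcal A^p}+\|a\|_{L^\infty L^2}\le A'$, and let $\zeta$ be a cutoff of width $\eta$. With constants depending only on $f,A',\eta$:

(a) $\|a\|_{\mathcal B^s}\lesssim1$ for $s\ge2p'=40/17$, and $\|\zeta f(a)\|_{\mathcal B^1}+\|\zeta F(a)\|_{\mathcal B^1}\lesssim1$.

(b) The function $b_K=-\sum_{d(j)\le c/10}G(1-S_K)\Box_j(\zeta f(a))$ satisfies $\|b_K\|_{\mathcal A^p}\lesssim K^{-1/60}$.

*Proof.* Let $w_j=(1+d(j))^{60}e^{\sigma d(j)}$. Interpolation between $L^2$ and $L^p$ gives
$$\|\Box_ja\|_{L^\infty L^{40/17}}\lesssim w_j^{-3/14},\qquad\|\Box_ja\|_{L^\infty L^q}\lesssim w_j^{-3/7}. \tag{8}$$
Since $60\cdot\frac3{14}>5+7$, the first claim in (a) follows. For the second, expand in power series and place three factors in $\mathcal B^3$ and the rest in $\mathcal B^\infty$.

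Put $g_0=\zeta f(a)$. The power series also gives $\|g_0\|_{\mathcal A^p}\lesssim1$. We need the further bound
$$\sum_j(1+\alpha(l))^{60}e^{\sigma\alpha(l)}\|\Box_jg_0\|_{L^\infty L^{p'}}\lesssim1. \tag{9}$$
This weight is submultiplicative, and $\zeta f(a)/a^3\in\mathcal A^\infty$. So it suffices to prove (9) for $a^3$.

Consider a product of three pieces of $a$, ordered so that $\alpha_1\ge\alpha_2\ge\alpha_3$. Its frequencies satisfy
$$\alpha\le(\alpha_1^2+\alpha_2^2+\alpha_3^2)^{1/2}+C\le\alpha_1+(\sqrt2-1)(\alpha_2+\alpha_3)+C .$$
Place the first factor in $L^p$, together with the polynomial weight, and the other two in $L^q$. Since $\sqrt2-1<3/7$ and $60\cdot\frac37>7$, the sums converge by (8), uniformly in $\sigma$. This proves (9).

Now fix $j=(l,m)$ with $d(j)\le c/10$ and $(1-S_K)\Box_j\ne0$. Put $y=\big||l|-c^2\big|$. Then $|m|\le2c/5$ and $y+|m|^2\gtrsim K^2$. Let $\tilde\Box_j$ be a slightly enlarged projection with $\tilde\Box_j\Box_j=\Box_j$.

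*Case 1: $y\le|m|^2/8$ or $y\ge2|m|^2$.* On the enlarged cube, $|\hat L|\gtrsim|z|+|m|^2\gtrsim K^2$, and all derivatives of $\hat L$ are $O(|\hat L|)$. So the kernel of $G\tilde\Box_j$ has $L^1$ norm $O(K^{-2})$. These cubes contribute $O(K^{-2}\|g_0\|_{\mathcal A^p})$.

*Case 2: $|m|^2/8<y<2|m|^2$.* Here $|m|\gtrsim K$ and $y<c^2/2$, so $d(j)=\alpha(l)=y^{1/2}$. The operator $G\tilde\Box_j$ is a time convolution with the spatial multipliers
$$k(t,\xi)=\beta(\xi-m)\Lambda^{-1}\int_0^\infty e^{il(t-s)}\beta_1(t-s)\sin(c^2s\Lambda)\,ds,$$
where $\beta\in C_c^\infty$ and $\beta_1$ is a Schwartz function.

One integration by parts gives $|k|\lesssim\langle|l|-c^2\Lambda(\xi)\rangle^{-1}$. The radial derivative of $c^2\Lambda$ is comparable to $|m|$ on the cube. Hence
$$\int|k(t,\xi)|\,d\xi\lesssim|m|^{-1}\log|m|\lesssim K^{-1/2}.$$
Combining this with (3), we get $\|k(t)\|_{L^1\to L^\infty}\lesssim\min(K^{-1/2},\langle t\rangle^{-3/2})$. Also $\|k(t)\|_{L^2\to L^2}\lesssim1$. Therefore
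$$\|G\tilde\Box_j\|_{L^\infty L^{p'}\to L^\infty L^p}\lesssim\int\min(K^{-1/2},\langle t\rangle^{-3/2})^{7/10}dt\lesssim K^{-1/60}.$$
Since $d(j)=\alpha(l)$, these cubes can be summed using (9). ∎

## 4. A decomposition on the whole time interval

We now work in the setting of Theorem 2. Implicit constants depend only on $f$ and $\mathcal G$ unless indicated. The symbol $o(1)$ refers to $c\to\infty$ with the other parameters fixed, uniformly in the solution and in $T$.

### 4.1 Truncation

Let $R_0\ge1$ bound $\mathcal G$ in $H^{70}$. Choose $R$ so that $\|v\|_{H^{70}}\le4R_0$ implies $\|v\|_\infty\le R-1$. Take $\tilde f\in C_c^\infty(\mathbb R)$ equal to $f$ on $[-R,R]$. For $0\le\zeta(t)\le1$ consider
$$i\psi_t=c^2\Lambda\psi+\Lambda^{-1}\zeta(t)\tilde f(\operatorname{Re}\psi). \tag{10}$$
By Gronwall's inequality, $H^1$ norms of solutions and $L^2$ norms of differences grow at most exponentially, at a rate independent of $c$. For fixed $c$, the operator $\Lambda^{-1}$ gains a derivative. So (10) is globally well posed in $H^3$, with continuous dependence on $\zeta$.

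Since $H^{70}$ is an algebra, we can fix $\eta\in(0,\frac12)$, independent of $c$ and $\zeta$, such that an $H^{70}$ norm of at most $2R_0$ at most doubles in time $\eta$.

Let $T_*$ be the largest time in the interval of Theorem 2 up to which the given solution satisfies $|\operatorname{Re}\psi|\le R$. In this section $T$ is a parameter in $[-2\eta,T_*]$. Put
$$\zeta=\zeta_T=\theta(1+t/\eta)\,\theta(1+(T-t)/\eta).$$
From now on $\psi=\psi^T$ is the global solution of (10) with the given data at $t=0$, and $u=\operatorname{Re}\psi$. For $T\ge0$ it agrees with the given solution on $[0,T]$. Note that $\zeta_{-2\eta}=0$.

Let $\mathcal S$ be the ball of radius $2R_0$ in $H^{70}$. Outside $[0,\max(T,0)]$, the nonlinearity acts for time at most $\eta$ on each side. Comparison with solutions starting in $\mathcal G$ at the two endpoints gives, for small $\delta$,
$$\|\psi\|_{L^\infty H^1}\lesssim1,\qquad\sup_{t\in\mathbb R}\operatorname{dist}_{L^2}(\psi(t),\mathcal S)\lesssim\delta, \tag{11}$$
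$$\psi=U(t)\psi_-+\Gamma(\zeta\tilde f(u)),\qquad\operatorname{dist}_{H^3}(\psi_-,\mathcal S)\lesssim\delta. \tag{12}$$
Lemma 3, Duhamel's formula and (11) also give
$$\sup_n\|u\|_{L^2_xL^\infty_t(I_n)}\lesssim1. \tag{13}$$

**Lemma 6.** There is $A=A(f,\mathcal G)$ with the following property. For every large $K_0$, if $\sigma=1/K_0$, $\delta\le\delta(K_0)$ and $c$ is large, then $\|S_{K_0}u\|_{\mathcal A^p}\le A-1$.

*Proof.* By (11), on each interval $|t-n\eta|\le\eta$ the function $\psi$ is $O(\delta)$-close in $L^2$ to a solution $\psi_n$ of (10) with $H^{70}$ norm at most $4R_0$. The function $\varphi=e^{ic^2t}\psi_n$ satisfies
$$\varphi_t=-i\Omega\varphi-i\zeta e^{ic^2t}\Lambda^{-1}f(\operatorname{Re}e^{-ic^2t}\varphi),\qquad 0\le\Omega\le|\xi|^2/2 .$$
Let $h=2\pi/c^2$ and $\partial_hv=(v(\cdot+h)-v)/h$. This operator commutes with multiplication by $e^{\pm ic^2t}$, and $\partial_hv$ is an average of $v_t$. Induction with the discrete Leibniz rule gives $\|\partial_h^k\psi_n\|_{H^{70-2k}}\lesssim1$ for $k\le34$ and $|t-n\eta|\le7\eta/8$.

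Glue the functions $\operatorname{Re}\psi_n$ with a smooth partition of unity supported in the intervals $|t-n\eta|\le3\eta/4$. The result $u^\sharp$ satisfies
$$\|u-u^\sharp\|_{L^\infty L^2}\lesssim\delta,\qquad\|u^\sharp\|_{L^\infty H^{70}}+\|\partial_h^{34}u^\sharp\|_{L^\infty L^2}\lesssim1 .$$
On a cube with $\alpha(l)\ge2$, the symbol $(h/(e^{i\tau h}-1))^{34}$ and its derivatives are $O(\alpha(l)^{-68})$. Hence, on the cubes that meet the support of $S_{K_0}$,
$$\|\Box_ju\|_{L^\infty L^p}\lesssim(1+d(j))^{-68}+\delta .$$
These cubes have $d(j)\lesssim K_0$, so $e^{\sigma d(j)}\lesssim1$. Summing gives $\|S_{K_0}u\|_{\mathcal A^p}\lesssim1+\delta K_0^{67}$. ∎

### 4.2 The decomposition

**Proposition 7.** There are $K_0$, $\sigma=1/K_0$, $\delta>0$ and $0<\kappa\le\sigma/1000$ such that the following holds for large $c$ and $T_*\le e^{\kappa c}$. For $T=T_*$ we have $|\psi|\le R-\frac12$ and $\|u\|_{L^\infty W^{1,q}}\lesssim1$. Moreover, for each $K\in[K_0,c/100]$ there is a real decomposition
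$$u=a_K+r_K,\qquad a_K=S_Ku+b_K,$$
such that, with $\varrho_K=r_K+ic^{-2}\Lambda^{-1}\partial_tr_K$ and constants independent of $K$,
$$\|b_K\|_{\mathcal A^p}+\|\varrho_K\|_{L^\infty H^{7/4}}+\|\varrho_K\|_{L^2W^{1,p}}+\|Lr_K\|_{L^2L^2}\lesssim1, \tag{14}$$
$$\|r_K\|_{L^2W^{i,p}}\lesssim K^{i-6/5}+o(1),\qquad i=0,1. \tag{15}$$

*Proof.* Let $\delta_1\in(0,1)$ be a constant to be chosen. Call a real decomposition $u=a+r$ *admissible* if
$$\|a\|_{\mathcal A^p}\le A,\qquad\|r\|_X\le2\delta_1,\qquad\|r\|_{L^\infty H^{7/4}}\le2 .$$
We show that an admissible decomposition produces a strictly better one, and then use continuity in $T$. An admissible $a=u-r$ is bounded in $L^\infty L^2$, so Lemma 5 applies to it.

*Step 1: the truncation is inactive.* Admissibility bounds $u(t)$ in $C^{1/4}(\mathbb R^3)$, uniformly in $t$. Interpolating with (11) gives $|u|\le R-\frac12$ for small $\delta$. Thus $\tilde f(u)=f(u)$. By (13) and duality,
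$$\|uh\|_Y\lesssim\|h\|_{L^2L^2},\qquad\|uh\|_{L^2(J\times\mathbb R^3)}\lesssim\|h\|_Z . \tag{16}$$

*Step 2: the source of the remainder.* Put $g_0=\zeta f(a)$, $g_1=\zeta(f(u)-f(a))$ and $a^*=\sum_{|\gamma|\le2}|\partial_x^\gamma a|$. The functions $u$ and $a^*$ are bounded, and $f$ vanishes to third order. The chain rule therefore gives
$$\sum_{|\gamma|\le2}|\partial_x^\gamma g_1|\lesssim\mathbf 1_J\Big(u^2|\nabla^2r|+|u|\,(|u|+a^*+|\nabla r|)(|r|+|\nabla r|)+(a^*)^2|r|\Big).$$
The first term has $Y$-norm $\lesssim\|\nabla^2r\|_Z$, by both parts of (16). For the second, use (16), the bound on $|u|+a^*+|\nabla r|$ in $L^\infty L^q$, and $1/p+1/q=1/2$.

For the third term, apply Sobolev's inequality in $t$ to each $e^{-ilt}\Box_ja$. With Lemma 5(a), this bounds $a^*$ in $L^{2p'}_xL^\infty_t(I_n)$. Hence
$$\|(a^*)^2r\|_{L^1_xL^2_t(I_n)}\lesssim\|r\|_{L^p_xL^2_t(I_n)}\le\|r\|_{L^2(I_n;L^p)} .$$
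Its $L^2$ norm is estimated as for the second term. Altogether,
$$\|g_1\|_{Y^2}\lesssim\|r\|_X\lesssim\delta_1 . \tag{17}$$

*Step 3: the exponentially small tail.* Let $g_2=\sum_{d(j)>c/10}\Box_jg_0$. By Lemma 5(a) and (7),
$$\|g_2\|_{L^1H^3}+\|g_2\|_{L^2L^2}\le C_\sigma|J|e^{-\sigma c/200}=o(1), \tag{18}$$
because $\kappa\le\sigma/1000$.

*Step 4: a better decomposition.* Take $b_K$ from Lemma 5 and set
$$a_K=S_Ku+b_K,\qquad\varrho_K=(1-S_K)\big(U(t)\psi_-+\Gamma(g_1+g_2)\big),\qquad r_K=\operatorname{Re}\varrho_K .$$
By (12), $u=a_K+r_K$. Also $\operatorname{Im}\varrho_K=c^{-2}\Lambda^{-1}\partial_tr_K$ and $Lr_K=-(1-S_K)(g_1+g_2)$.

The free part of $\varrho_K$ is $U(t)\varphi_K$, where $\varphi_K$ has frequencies $|\xi|\ge K$ and $\|\varphi_K\|_{H^3}\lesssim\delta+K^{-1}$. By Minkowski's inequality, Lemma 4(a) and (18), $\Gamma g_2$ is $o(1)$ in $L^\infty H^3\cap L^2W^{2,p}$. Lemmas 4 and 5 and (17) now give (14) and (15). They also give
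$$\|\varrho_K\|_{L^\infty H^{7/4}}\le C(\delta+K^{-1}+\delta_1)+o(1),$$
$$\|r_K\|_X\le C\big(\delta+K^{-1}+(K^{-1/6}+\kappa)\delta_1\big)+o(1).$$
By Lemma 6, $\|a_{K_0}\|_{\mathcal A^p}\le A-1+CK_0^{-1/60}$.

The constant $C$ depends only on $f$ and $\mathcal G$. Choose first $\delta_1$ small, then $K_0$ large, then $\delta$ and $\kappa$ small, and finally $c$ large. We obtain
$$\|a_{K_0}\|_{\mathcal A^p}\le A,\qquad\|r_{K_0}\|_X\le\delta_1,\qquad\|r_{K_0}\|_{L^\infty H^{7/4}}\le1 . \tag{19}$$

*Step 5: continuity in $T$.* For $T=-2\eta$ the solution is free. Step 4 with $g_0=g_1=g_2=0$ then gives (19).

For fixed $c$, the source $\zeta_T\tilde f(u^T)\in L^1H^3$ is uniformly continuous in $T\in[-2\eta,T_*]$. By Lemma 4(a), $u^{T'}-u^T$ is therefore small in $X\cap L^\infty H^{7/4}$ when $|T'-T|$ is small, uniformly in $T$. If (19) holds at $T$, adding this difference to the remainder gives an admissible decomposition at $T'$. Step 4 restores (19) at $T'$. Finitely many such steps reach $T_*$, where Step 4 gives (14) and (15) for every $K$.

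The bound on $u$ in $L^\infty W^{1,q}$ follows from (19) and Lemma 5(a). Finally,
$$\psi=a_{K_0}+ic^{-2}\Lambda^{-1}\partial_ta_{K_0}+\varrho_{K_0}$$
is bounded in $L^\infty C^{1/4}$, because $|\tau|/c^2\le d^2$ and the kernel of $\Lambda^{-1}$ has $L^1$ norm one. As in Step 1, $|\psi|\le R-\frac12$. ∎

The bound $|\psi|\le R-\frac12$ shows that $T_*$ is the endpoint of the interval in Theorem 2. This proves the first assertion of that theorem. From now on $T=T_*$.

## 5. The Noether identity

### 5.1 The slow derivative

Put $g=\zeta f(u)$ and $D_0=(1-\Lambda^{-1})\partial_t$. Then $D_0u=\Omega\operatorname{Im}\psi$, and (10) gives
$$\frac{d\mathcal K}{dt}=-\int g\,D_0u\,dx . \tag{20}$$
We add a multiple of $L$ to $D_0$ so that the result differentiates only the coefficients of a modulated Fourier series. Define
$$b(s,y)=\chi_0(4|y|)\sum_{k\in\mathbb Z}\chi_0(8(s-k))\,\frac{s/\langle y\rangle-k}{\langle y\rangle^2-s^2},\qquad(s,y)\in\mathbb R\times\mathbb R^3 .$$
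For $k\ne\pm1$ the denominator does not vanish on the support. For $k=\pm1$ the quotient equals $-1/(\langle y\rangle(s\pm\langle y\rangle))$. So $b$ is smooth, real and odd, and $b$ and all its derivatives are $O(\langle s\rangle^{-1})$.

Let $B$ have symbol $ib(\tau/c^2,\xi/c)$, and put $D=D_0+BL$. Both operators are real and skew-symmetric, and $B$ is bounded on $L^2L^2$. By construction,
$$D\ \text{ has symbol }\ i(\tau-kc^2)\qquad\text{for }|\xi|\le c/4,\quad|\tau-kc^2|\le c^2/8 . \tag{21}$$
In this region $D$ generates a time translation combined with the opposite shift of the fast phase.

Everywhere, the symbol of $D$ and its derivatives are $O(c^2+|\tau|)$. Use (21) when $d(j)\le c/30$ and this crude bound otherwise. The kernel of $D\tilde\Box_j$ then has $L^1$ norm $O((1+d(j))^4)$. In particular, $\|Dh\|_{L^\infty L^s}\lesssim\|h\|_{\mathcal B^s}$.

Fix $\eta'\in(0,1)$ and suppose $T\ge2\eta'$. Put $\chi(t)=\theta(t/\eta')\theta((T-t)/\eta')$, so that $\zeta=1$ on $\operatorname{supp}\chi$. Fix $K\ge K_0$ and write $a=a_K$, $r=r_K$. By (11) and (14), $\|a\|_{\mathcal A^p}+\|a\|_{L^\infty L^2}\le C(K)$, so Lemma 5(a) applies.

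**Lemma 8 (approximate chain rule).** Let $\mathcal R_h=D(\chi h(a))-\chi'h(a)-\chi h'(a)Da$. Then
$$\|\mathcal R_F\|_{L^1L^1}+\|\mathcal R_f\|_{L^1L^2}=o(1).$$

*Proof.* Constants in this proof may depend on $K,\sigma,\eta'$. For $n\ge3$, expand $\chi a^n$ into the products $\Box_{j_0}\chi\prod_{i=1}^n\Box_{j_i}a$. Put $M=\sum_{i=0}^n(d(j_i)+1)$. Each factor, and the product, has Fourier support in $\{d\le M\}$.

If $M\le c/20$, then by (21) $D$ acts on the $i$-th factor as $\partial_t-ik_ic^2$ for some integer $k_i$. It acts on the product as $\partial_t-i(\sum k_i)c^2$. So the Leibniz rule holds exactly.

If $M>c/20$, the Leibniz defect is at most the product of the norms of the factors times
$$CM^{11}\lesssim e^{-\sigma c/200}e^{\sigma M/5}.$$
For the $L^1_x$ bound place three factors of $a$ in $\mathcal B^3$, and for the $L^2_x$ bound place them in $\mathcal B^6$. Place all other factors in $\mathcal B^\infty$. The total defect of $\chi a^n$ is then at most $C^ne^{-\sigma c/200}$, uniformly in $t$.

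The Gevrey decay of $\chi$ and (21) give $\|D\chi-\chi'\|_\infty\lesssim e^{-\sigma c/200}$. Since $f$ and $F$ are entire, we can sum over $n$ and get
$$\|\mathcal R_F(t)\|_1+\|\mathcal R_f(t)\|_2\lesssim e^{-\sigma c/200}.$$
Outside $J$ we have $\mathcal R_h=D(\chi h(a))$, so by (7) these norms are also $O(\langle\operatorname{dist}(t,J)\rangle^{-2})$. Their time integrals are thus $O(|J|e^{-\sigma c/400})=o(1)$. ∎

### 5.2 Proof of Theorem 2

Brackets now denote space-time integrals. Since $Lu=-g$, (20) gives
$$\int\chi'\mathcal K\,dt=\langle\chi g,D_0u\rangle=\langle\chi f(u),Du\rangle+\langle\chi g,Bg\rangle . \tag{22}$$

Let $\check b(t,y)$ be the inverse Fourier transform of $b$ in $s$. Plancherel's theorem and Sobolev's inequality in $y$ give $\int|t|\sup_y|\check b(t,y)|\,dt<\infty$. The time kernel of $B$ is $c^2\check b(c^2t,\xi/c)$, up to a factor $i$. By skew-symmetry,
$$|\langle\chi g,Bg\rangle|\lesssim\|g\|_{L^\infty L^2}^2\iint|\chi(t)-\chi(s)|\,c^2\sup_y|\check b(c^2(t-s),y)|\,dt\,ds\lesssim c^{-2}. \tag{23}$$

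The symbol of $D$ vanishes at the origin, so $\iint D(\chi F(a))=0$. Also $\langle\chi f(a),Dr\rangle=-\langle D(\chi f(a)),r\rangle$. Both identities hold for each piece $\Box_j$ of $\chi F(a)$ or $\chi f(a)$, and (7) allows us to sum them. Since $r$ is bounded in $L^\infty L^2$, Lemma 8 yields
$$\langle\chi f(a),Da\rangle=-\iint\chi'F(a)+o(1),$$
$$\langle\chi f(a),Dr\rangle=-\iint\chi'f(a)r-\langle\chi f'(a)r,Da\rangle+o(1).$$
Put $g_3=\chi(f(u)-f(a))$. Expanding $u=a+r$, we arrive at
$$\begin{aligned}\langle\chi f(u),Du\rangle+\iint\chi'F(u)={}&\iint\chi'\big(F(u)-F(a)-f(a)r\big)\\&+\big\langle\chi\big(f(u)-f(a)-f'(a)r\big),Da\big\rangle+\langle g_3,Dr\rangle+o(1).\end{aligned} \tag{24}$$

All three terms on the right are quadratic in $r$. To estimate them, put $w=|u|+|\nabla u|+|r|+|\nabla r|$. By Proposition 7, $w$ is bounded in $L^\infty L^q$, and $u,a,r$ are bounded pointwise, uniformly in $K$.

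*First term.* The integrand is $O(|\chi'|w^2r^2)$. By (15), the integral is at most $C(\eta')K^{-12/5}+o(1)$.

*Second term.* By (21), the kernel of $DS_K$ has $L^1$ norm $O(K^2)$. The function $b_K=u-S_Ku-r$ is bounded in $\mathcal A^p\cap L^\infty L^2$, hence in $\mathcal B^q$ by Lemma 5(a). So $\|Da\|_{L^\infty L^q}\lesssim K^2$, and the term is at most
$$C\|w\|_{L^\infty L^q}\|r\|_{L^2L^p}^2\|Da\|_{L^\infty L^q}\lesssim K^{-2/5}+o(1).$$

*Third term.* We have $|g_3|\lesssim w|r|$ and $|\nabla g_3|\lesssim w^2(|r|+|\nabla r|)$. By (15),
$$\|g_3\|_{L^2L^2}+\|\nabla g_3\|_{L^2L^{p'}}\lesssim K^{-1/5}+o(1).$$
Moreover,
$$\langle g_3,Dr\rangle=\langle\nabla g_3,(\Lambda+1)^{-1}\nabla\operatorname{Im}\varrho_K\rangle+\langle g_3,BLr\rangle .$$
The operator $(\Lambda+1)^{-1}$ is uniformly bounded on $L^p$ by Mikhlin's theorem. By (14), this term is $O(K^{-1/5})+o(1)$.

Combine (22)–(24), and let first $c\to\infty$ and then $K\to\infty$. For each fixed $\eta'$ we get
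$$\int\chi'(t)\Big(\mathcal K+\int F(u)\,dx\Big)dt=o(1). \tag{25}$$

It remains to evaluate the two end layers. For $|t-t_0|\le\eta'$, (10) and (11) give
$$\|\psi(t)-e^{-ic^2(t-t_0)}\psi(t_0)\|_2\lesssim\sqrt{\eta'}.$$
Also $|d\mathcal K/dt|\le\|\nabla g\|_2\|\nabla\psi\|_2\lesssim1$ by (20). The function $\vartheta\mapsto\int F(\operatorname{Re}e^{-i\vartheta}\psi(t_0))\,dx$ is bounded and periodic, with mean $\int\bar F(|\psi(t_0)|)$. Taking $t_0=0$ and $t_0=T$ and integrating by parts once, we find that the left side of (25) equals
$$E_c(\psi(0))-E_c(\psi(T))+O(\sqrt{\eta'})+O_{\eta'}(c^{-2}).$$
If $T<2\eta'$, the same continuity bounds give $|E_c(\psi(T))-E_c(\psi(0))|\lesssim\sqrt{\eta'}$ directly. Letting $\eta'\to0$ proves Theorem 2. ∎

## 6. Proof of Theorem 1

The next lemma is standard concentration compactness [CL]. We include the proof to cover our class of nonlinearities.

**Lemma 9.** Assume (A), (B) and $E_\mu<0$. Then $\mathcal G_\mu$ is nonempty and bounded in every $H^s$. If $\|v_n\|_2^2\to\mu$ and $\limsup E(v_n)\le E_\mu$, then $\operatorname{dist}_{H^1}(v_n,\mathcal G_\mu)\to0$.

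*Proof.* The hypotheses give $\bar F(\rho)\ge-C\min(\rho^2,\rho^4)$ and $|\bar F'(\rho)|\lesssim\rho^3+\rho^5$. So $E_\mu$ is finite, $v_n$ is bounded in $H^1$, and $\liminf\|v_n\|_4>0$. By Lions' non-vanishing lemma, after translations and passing to a subsequence, $v_n\rightharpoonup Q\ne0$. The Brezis–Lieb lemma gives
$$E(v_n)=E(Q)+E(v_n-Q)+o(1),$$
and the mass splits in the same way.

Suppose $\|v\|_2^2=\mu'\in(0,\mu]$. Testing with $v((\mu'/\mu)^{1/3}\,\cdot)$ shows that $E(v)\ge(\mu'/\mu)E_\mu$, with strict inequality if $\mu'<\mu$. If $\|Q\|_2^2<\mu$, applying this to $Q$ and to $v_n-Q$ gives $\liminf E(v_n)>E_\mu$, a contradiction.

Hence $v_n\to Q$ in $L^2$ and $\limsup E(v_n-Q)\le0$. Since $\bar F\ge-C\rho^2$, it follows that $v_n\to Q$ in $H^1$ and $Q\in\mathcal G_\mu$.

Every minimizer solves $-\frac12\Delta Q+V(|Q|^2)Q+\omega Q=0$, where $V(\rho^2)=\bar F'(\rho)/\rho$ is smooth and bounded below. Testing with $Q$ bounds $\omega$ uniformly on $\mathcal G_\mu$. Kato's inequality gives $-\Delta|Q|\le C|Q|$. Hence $|Q|\le C'(1-\Delta)^{-1}|Q|$ is uniformly bounded. Elliptic regularity then gives uniform bounds in every $H^s$. ∎

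Apply Theorem 2 with $\mathcal G=\mathcal G_\mu$, and call its constants $\delta_0,\kappa,R$. We may assume $\varepsilon\le\delta_0$. By time reversal it suffices to treat $t\ge0$.

An $H^3$ solution of (2) continues as long as $u$ stays bounded, by the tame estimate for $f(u)$ in $H^3$. By Theorem 2, it therefore cannot blow up at a time $t\le e^{\kappa c}$ before its $H^1$ distance to $\mathcal G_\mu$ reaches $\varepsilon$.

Suppose Theorem 1 fails. Then there are $c_n\to\infty$, solutions $\psi_n$ with $\operatorname{dist}_{H^3}(\psi_n(0),\mathcal G_\mu)\to0$, and first times $T_n\le e^{\kappa c_n}$ at which
$$\operatorname{dist}_{H^1}(\psi_n(T_n),\mathcal G_\mu)=\varepsilon .$$
Theorem 2 applies on $[0,T_n]$. On that interval $I=\frac12\|\psi_n\|_2^2+O(c_n^{-2})$, so $\|\psi_n(T_n)\|_2^2\to\mu$.

The symbol of $\Lambda\Omega$ lies between $|\xi|^2/2$ and $|\xi|^2/2+C|\xi|^4/c^2$. Since $\psi_n(0)$ is bounded in $H^3$,
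$$E(\psi_n(T_n))\le E_{c_n}(\psi_n(T_n))=E_{c_n}(\psi_n(0))+o(1)=E_\mu+o(1).$$
Lemma 9 now gives $\operatorname{dist}_{H^1}(\psi_n(T_n),\mathcal G_\mu)\to0$, a contradiction. ∎

## References

[AS] M. Amin, D. Shirokoff, *Flat-top oscillons in an expanding universe*, Phys. Rev. D 81 (2010); arXiv:1002.3380.

[Ba] D. Bambusi, *Exponential stability of breathers in Hamiltonian networks of weakly coupled oscillators*, Nonlinearity 9 (1996).

[BBG] D. Bambusi, A. Belloni, F. Giuliani, *Non relativistic limit of the nonlinear Klein–Gordon equation: uniform in time approximation of KAM solutions*, arXiv:2501.17691.

[BLZ] W. Bao, Y. Lu, Z. Zhang, *Convergence rates in the nonrelativistic limit of the cubic Klein–Gordon equation*, arXiv:2304.06920.

[CIW] A. Carbery, M. Iliopoulou, H. Wang, *Some sharp inequalities of Mizohata–Takeuchi-type*, Rev. Mat. Iberoam. 40 (2024); arXiv:2302.11877.

[CL] T. Cazenave, P.-L. Lions, *Orbital stability of standing waves for some nonlinear Schrödinger equations*, Comm. Math. Phys. 85 (1982).

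[GGSZ] O. Gomide, M. Guardia, T. Seara, C. Zeng, *On small breathers of nonlinear Klein–Gordon equations via exponentially small homoclinic splitting*, Invent. Math. 240 (2025).

[GHL] L. Gauckler, E. Hairer, C. Lubich, *Long-term analysis of semilinear wave equations with slowly varying wave speed*, Comm. Partial Differential Equations 41 (2016).

[GV] V. Gelfreich, A. Vieiro, *Interpolating vector fields for near identity maps and averaging*, Nonlinearity 31 (2018).

[KKT] S. Kasuya, M. Kawasaki, F. Takahashi, *I-balls*, Phys. Lett. B 559 (2003).

[KRS] C. Kenig, A. Ruiz, C. Sogge, *Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators*, Duke Math. J. 55 (1987).

[Lu] N. Lu, *Small generalized breathers with exponentially small tails for Klein–Gordon equations*, arXiv:1307.6387.

[LW] Z. Lei, Y. Wu, *Non-relativistic limit for the cubic nonlinear Klein–Gordon equations*, arXiv:2309.10235.

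[MN] N. Masmoudi, K. Nakanishi, *From nonlinear Klein–Gordon equation to a system of coupled nonlinear Schrödinger equations*, Math. Ann. 324 (2002).

[MTY] K. Mukaida, M. Takimoto, M. Yamada, *On longevity of I-ball/oscillon*, JHEP (2017); arXiv:1612.07750.

[NS] K. Nakanishi, W. Schlag, *Invariant Manifolds and Dispersive Hamiltonian Evolution Equations*, EMS, 2011.

[P1], [P2] S. Pasquali, *Dynamics of the nonlinear Klein–Gordon equation in the nonrelativistic limit, I and II*, arXiv:1703.01609 and arXiv:1712.03768.

[PPP] D. Pelinovsky, T. Penati, S. Paleari, *Existence, linear stability and long-time nonlinear stability of Klein–Gordon breathers in the small-amplitude limit*, arXiv:1905.11647.

[SK] H. Segur, M. Kruskal, *Nonexistence of small-amplitude breather solutions in $\phi^4$ theory*, Phys. Rev. Lett. 58 (1987).

[T] T. Tao, *A (concentration-)compact attractor for high-dimensional non-linear Schrödinger equations*, Dyn. Partial Differ. Equ. 4 (2007).
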